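\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Quasigeodesics and Serre's Theorem]{Morse Theory of Quasigeodesics in Alexandrov Spaces: Serre's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We set up a critical point theory for paths in a compact Alexandrov space with curvature bounded below. Its critical points are exactly the quasigeodesics of Perelman and Petrunin. The construction uses neither local uniqueness of geodesics nor approximation by smooth manifolds. As an application we extend Serre's theorem: any two points of a compact Alexandrov space of positive dimension are joined by infinitely many quasigeodesics. If the space has dimension $n$, diameter $d$ and no boundary, their lengths meet every interval of length $(2n+2)d$ in the positive half-line.
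\end{abstract}

\maketitle

\section{Introduction}
Morse showed that the homology of the space of paths between two points of a Riemannian manifold forces the existence of geodesics joining them. In 1951, Serre \cite{Serre} proved that for a closed manifold this homology is never finitely generated, and deduced:

\begin{theorem}
Any two points of a closed connected Riemannian manifold of positive dimension are joined by infinitely many geodesics.
\end{theorem}

Schwarz \cite{Schwarz} later found $k$ such geodesics of length at most $Ck$, with $C$ depending on the metric. Nabutovsky and Rotman \cite{NR} obtained the bound $4nk^2d$, which involves only the dimension $n$ and the diameter $d$.

It is natural to ask what remains of this theory in an Alexandrov space with curvature bounded below \cite{BGP}. For geodesics the theorem is false. A geodesic cannot pass through a conical point, and already on a sphere with two conical points there are pairs joined by a single geodesic (Example 1 below). The accepted substitute is the class of quasigeodesics. These were introduced on convex surfaces by Alexandrov, and in general by Perelman and Petrunin \cite{PP, Pet}. A quasigeodesic issues from every point in every direction, and on a Riemannian manifold without boundary quasigeodesics are just geodesics. Our subject is the two-point boundary problem for these curves.

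The topological half of Serre's argument carries over without change. The difficulty is to deform a family of paths to a family of shorter ones. Shortest paths between nearby points need not be unique, so replacing arcs by chords is not a continuous operation. Nor can one work with Riemannian approximations, which are not available for a general Alexandrov space.

We avoid both devices by working with $1$-Lipschitz paths $\gamma:[0,T]\rightarrow X$ and taking the duration $T$, rather than the length, as the functional. The duration is continuous in the uniform topology and has compact sublevel sets. We will show that it can be decreased continuously near any path of positive duration that is not a quasigeodesic. This leads to the main result of the paper.

\begin{theorem}\label{main}
Let $X$ be a compact Alexandrov space of dimension $n\geq 1$ and diameter $d$. Let $p,q\in X$ and $a\geq 0$.
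\begin{enumerate}
\item If $X$ has no boundary, or more generally if $X$ is not contractible, there is a quasigeodesic from $p$ to $q$ with length in $(a,\,a+(2n+2)d\,]$.
\item In all cases there is one with length in $(a,\,a+(4n+4)d\,]$.
\end{enumerate}
\end{theorem}

In particular, $p$ and $q$ are joined by infinitely many quasigeodesics. In case (1) there are, for each $k$, at least $k$ of them with distinct lengths not exceeding $(2n+2)kd$. The bound is linear in $k$ and is independent of the curvature bound and the volume. As in Serre's theorem, the curves are distinct as parametrized curves, and their images may coincide. We do not claim that the constants are optimal.

Two ideas in the proof come from earlier work. The variation of a single curve by a gradient flow is taken from Petrunin's proof of the generalized Lieberman lemma \cite[2.3.2]{Pet}, where it is applied to a minimizer. What we add is a choice of parametrization that makes the variation, and the gain in duration, continuous in the curve. Shortening a long path piece by piece, using detours to a fixed point, follows Nabutovsky and Rotman \cite{NR}. We carry it out over a cover of $X$ by $n+1$ sets, so that the cost does not depend on the dimension of the family of paths.

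Let us also mention other variational results for singular spaces. Pogorelov \cite{Pog} found three closed quasigeodesics on every convex surface, by smooth approximation. Lin \cite{Lin} and Papasoglu and Swenson \cite{PS} proved min-max theorems under an upper curvature bound, where geodesics are locally unique. Perelman's Morse theory \cite{Per2} concerns functions on the Alexandrov space itself. A general deformation theory for continuous functionals on metric spaces is given in \cite{CDM}.

\section{Quasigeodesics and Gradient Flows}
In this section we fix notation and recall what we need from Alexandrov geometry, following \cite{Pet}. Throughout, $X$ is a compact Alexandrov space with curvature bounded below, of dimension $1\leq n<\infty$ and diameter $d$. The distance is written $|xy|$. The covering dimension of $X$ is $n$ \cite{BGP}. If $X$ has boundary, its double is an $n$-dimensional Alexandrov space without boundary \cite{Per1}. If $X$ has no boundary, then $H^n(X;\mathbb{Z}_2)\neq 0$ \cite[Lemma 1]{GP}, so $X$ is not contractible.

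\begin{definition}
Let $U\subset X$ be open and $\lambda\in\R$. A locally Lipschitz function $f:U\rightarrow \R$ is \textbf{$\lambda$-concave} if $f(\gamma(t))-\lambda t^2/2$ is concave for every unit speed geodesic $\gamma$ in $U$. If $X$ has boundary, we require this of the pullback of $f$ to the double.
\end{definition}

Negative values of $\lambda$ are allowed. Near any point other than $z$, the function $\dist_z$ is $\lambda$-concave for some $\lambda$.

\begin{definition}
A curve $\gamma:[0,T]\rightarrow X$, with $T>0$, is a \textbf{quasigeodesic} if for every $\lambda\in\R$ and every $\lambda$-concave $f:U\rightarrow \R$, the function $f(\gamma(t))-\lambda t^2/2$ is concave on each component of $\gamma^{-1}(U)$.
\end{definition}

It is a nontrivial consequence of this definition that a quasigeodesic has unit speed \cite[Section 5]{Pet}. Its length is therefore $T$.

A $\lambda$-concave function has a gradient $\nabla_xf$ at each point, and a local gradient flow $\Phi_f^t$ for $t\geq 0$. We write $|c'|$ for the metric speed of a Lipschitz curve $c$.

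\begin{lemma}\label{speed}
Let $f:U\rightarrow\R$ be $\lambda$-concave and let $K\subset U$ be compact. There are $t_0,\Lambda>0$ such that $\Phi_f^t(x)$ is defined and Lipschitz for $(x,t)\in K\times[0,t_0]$, and the following holds. If $c$ is a Lipschitz curve in $K$ and $\theta$ is a Lipschitz function with values in $[0,t_0]$, then almost everywhere $|(f\circ c)'|\leq \Lambda|c'|$, and $\tilde c(s)=\Phi_f^{\theta(s)}(c(s))$ satisfies
$$|\tilde c\,'|^2\leq e^{2\lambda\theta}\left(|c'|^2+2(f\circ c)'\theta'+\Lambda^2(\theta')^2\right).$$
\end{lemma}

This is the infinitesimal form of the distance estimate \cite[Lemma 2.1.4(iii)]{Pet}; compare \cite[Lemma 2.2.1]{Pet}. The constant $\Lambda$ is a Lipschitz constant of $f$ near $K$. The estimate is stated there for $U=X$, but its proof involves only the shortest paths between the two gradient curves being compared. For nearby points of $K$ and small times, these lie in $U$.

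\medskip\noindent\textbf{Example 1.} Let $X$ be the spherical suspension of a circle of length less than $2\pi$, so that $d=\pi$. Let $p$ be a pole and let $q$ be a point other than the poles. A geodesic from $p$ is a meridian and cannot be continued through the opposite pole. Hence exactly one geodesic joins $p$ to $q$. Quasigeodesics do continue through the poles. Those from $p$ to $q$ have the positive numbers $2\pi j\pm|pq|$ as their lengths. Letting $q$ approach $p$, we see that the constant $2n+2$ in Theorem \ref{main} cannot be replaced by a number smaller than $2$.

\section{The Space of Timed Paths}
\subsection{Basic Construction}

\begin{definition}
A \textbf{timed path} is a $1$-Lipschitz map $\gamma:[0,T]\rightarrow X$, where $T\geq 0$. We call $T=T(\gamma)$ its \textbf{duration} and write $e(\gamma)=\gamma(T)$. Let $\Pa(p)$ be the set of timed paths starting at $p$, and let $\Pa(p,q)\subset \Pa(p)$ consist of those ending at $q$.
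\end{definition}

Extend each timed path to $[0,\infty)$ by a constant, and use the metric
$$|T(\gamma_1)-T(\gamma_2)|+\sup_t|\gamma_1(t)\gamma_2(t)|.$$
Then $T$ and $e$ are continuous. By the Arzel\`a--Ascoli theorem, the sets $\{T\leq b\}$ are compact. Concatenation $\gamma*\sigma$ and reversal $\bar\sigma$ are continuous, and durations add under concatenation. For $u\in[0,1]$, let $\sigma_u$ be the restriction of $\sigma$ to $[0,uT(\sigma)]$. The family
\begin{equation}\label{spur}
\gamma*\sigma_u*\overline{\sigma_u},\qquad 0\leq u\leq 1,
\end{equation}
joins $\gamma$ to $\gamma*\sigma*\bar\sigma$ with fixed endpoints, and is continuous in $(\gamma,\sigma,u)$.

We also need short paths that depend continuously on their initial point. The following construction is essentially that of Mitsuishi and Yamaguchi \cite{MY}.

\begin{lemma}\label{contract}
For each $x\in X$ and all sufficiently small $r>0$, there is a continuous family of timed paths $\sigma(y)$, $y\in B(x,r)$, where $\sigma(y)$ has duration $2r$ and runs from $y$ to $x$ inside $B(x,r)$.
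\end{lemma}
\begin{proof}
The space of directions at $x$ is compact. So there is a finite set $Z\subset X\setminus\{x\}$ such that every direction at $x$ makes an angle at most $\pi/4$ with a shortest path to some point of $Z$. Put
$$f=\min_{z\in Z}\,(\dist_z-|zx|).$$
Near $x$ this function is $1$-Lipschitz and $\lambda$-concave for some $\lambda>0$, and $f(x)=0$. The first variation formula along a shortest path from $x$ to $y$ gives
$$f(y)\leq -\tfrac{1}{\sqrt2}|xy|+\tfrac{\lambda}{2}|xy|^2.$$
Let $\xi$ be the direction of a shortest path from $y\neq x$ to $x$. By \cite[Lemma 1.3.3]{Pet},
$$\langle \xi,\nabla_yf\rangle\geq \frac{f(x)-f(y)-\lambda|xy|^2/2}{|xy|}\geq \tfrac{1}{\sqrt2}-\lambda|xy|\geq \tfrac12$$
when $|xy|$ is small. Thus the distance to $x$ decreases at rate at least $1/2$ along a gradient curve, until the curve reaches $x$. It then stays at $x$, which is a local maximum of $f$. Since $|\nabla f|\leq 1$, we may take $\sigma(y)(t)=\Phi_f^t(y)$ for $0\leq t\leq 2r$.
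\end{proof}

In particular, $X$ is locally contractible. Being compact and finite dimensional, it is a retract of a finite polyhedron.

\subsection{Homotopy Type}
Let $\Omega(p,q)$ be the space of all continuous paths $[0,1]\rightarrow X$ from $p$ to $q$. Given a timed path $\gamma$ of duration $T$, we write
$$c_\gamma(s)=\gamma(Ts),\qquad 0\leq s\leq 1.$$

\begin{lemma}\label{weak}
The map $\gamma\mapsto c_\gamma$ is a weak homotopy equivalence from $\Pa(p,q)$ to $\Omega(p,q)$.
\end{lemma}
\begin{proof}
Consider $e:\Pa(p)\rightarrow X$, and let $V=B(x,r)$ be as in Lemma \ref{contract}. The maps
$$\gamma\mapsto \big(e(\gamma),\ \gamma*\sigma(e(\gamma))\big),\qquad (y,\gamma)\mapsto\gamma*\overline{\sigma(y)}$$
between $e^{-1}(V)$ and $V\times\Pa(p,x)$ are inverse fibre homotopy equivalences, by (\ref{spur}). A locally fibre homotopy trivial map to a paracompact space has the weak covering homotopy property, and hence an exact homotopy sequence \cite{Dold}. The space $\Pa(p)$ is contracted by $(\gamma,u)\mapsto\gamma_u$. Now $\gamma\mapsto c_\gamma$ is a fibre map from $\Pa(p)$ to the usual path fibration, whose total space is also contractible. Comparing the two exact sequences proves the lemma.
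\end{proof}

The next lemma is Serre's argument in the form that we need.

\begin{lemma}\label{serre}
If $X$ is not contractible, there is no $b$ for which the subspace $\{T\leq b\}$ carries all the homology of $\Pa(p,q)$.
\end{lemma}
\begin{proof}
Suppose there is such a $b$. The space $\Omega(p,q)$ has the homotopy type of a CW complex \cite{Milnor}, and a map from the compact set $\{T\leq b\}$ to a CW complex lands in a finite subcomplex. By Lemma \ref{weak}, the total homology $H_*(\Omega(p,q);\mathbb{Z})$ is finitely generated.

In degree zero this says that $\pi_1(X)$ is finite. The universal cover $Y$ is then a compact retract of a finite polyhedron. It is not contractible: otherwise $\pi_1(X)$ would be torsion free, hence trivial, and $X$ would be contractible. So there is a field $\mathbb{F}$ for which the top nonzero degree $i$ of $H_*(Y;\mathbb{F})$ is positive. The loop space of $Y$ is homotopy equivalent to a component of $\Omega(p,q)$, so its homology over $\mathbb{F}$ has a top nonzero degree $j$. In the spectral sequence of the path fibration of $Y$, the term $E^2_{i,j}$ is nonzero and no differential enters or leaves it. This contradicts the contractibility of the total space.
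\end{proof}

\section{Critical Points of the Duration}
\subsection{First Variation}

\begin{definition}
A \textbf{test} is a triple $(f,\lambda,\tau)$, where $f:U\rightarrow\R$ is $\lambda$-concave and $\tau\geq0$ is a smooth function with compact support in $(0,1)$. It \textbf{applies} to a timed path $\gamma$ if $T=T(\gamma)>0$ and $c_\gamma(\supp\tau)\subset U$. In that case we set
$$J(\gamma)=\int_0^1\Big(\lambda T\tau-\frac1T\,(f\circ c_\gamma)\,\tau''\Big)\,ds.$$
\end{definition}

Here and below, products with $\tau$ or its derivatives are understood to vanish off $\supp\tau$. A test applies to an open set of timed paths. No derivative of $\gamma$ appears in $J$, so $J$ is continuous on that set.

\begin{lemma}\label{critical}
A timed path of positive duration is a quasigeodesic if and only if $J(\gamma)\geq0$ for every test that applies to it. The set $\mathcal{S}(p,q)$ of lengths of quasigeodesics from $p$ to $q$ is closed in $(0,\infty)$.
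\end{lemma}
\begin{proof}
For fixed $f$ and $\lambda$, the inequalities $J(\gamma)\geq 0$ say that $(f\circ c_\gamma)''\leq\lambda T^2$ as distributions on $c_\gamma^{-1}(U)\cap(0,1)$. Since $f\circ c_\gamma$ is continuous, this is the concavity condition in the definition of a quasigeodesic. It follows that the quasigeodesics form a closed subset of $\{T>0\}$. Their lengths equal their durations, and the sublevel sets of $T$ are compact. Hence $\mathcal{S}(p,q)$ is closed in $(0,\infty)$.
\end{proof}

\begin{lemma}\label{local}
Suppose that $\beta\in\Pa(p,q)$ has positive duration and is not a quasigeodesic. Then there are an open neighborhood $W$ of $\beta$, a number $t_1>0$, and a continuous map
$$h:W\times[0,t_1]\rightarrow\Pa(p,q)$$
such that $h(\gamma,0)=\gamma$ and $T(h(\gamma,t))<T(\gamma)$ for $t>0$.
\end{lemma}
\begin{proof}
Choose a test $(f,\lambda,\tau)$ with $J(\beta)<0$, and a compact neighborhood $K\subset U$ of $c_\beta(\supp\tau)$. Choose $W$ and $\eta>0$ so that every $\gamma\in W$ satisfies
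$$c_\gamma(\supp\tau)\subset \operatorname{int}K,\qquad \tfrac12T(\beta)<T(\gamma)<2T(\beta),\qquad J(\gamma)<-\eta.$$
Fix $\gamma\in W$ and write $c=c_\gamma$ and $T=T(\gamma)$. For small $t\geq0$, put
$$c_t(s)=\Phi_f^{t\tau(s)}(c(s)),$$
with $c_t(s)=c(s)$ off $\supp\tau$. This is a Lipschitz path from $p$ to $q$, and it depends continuously on $(\gamma,t)$ in the uniform topology.

We have $|c'|\leq T$. Lemma \ref{speed} and the inequality $\sqrt{T^2+v}\leq T+v/(2T)$ give
$$|c_t'|\leq e^{\lambda t\tau}\Big(T+\frac tT(f\circ c)'\tau'+\frac{t^2\Lambda^2(\tau')^2}{2T}\Big).$$
Also $|(f\circ c)'|\leq\Lambda T$ near $\supp\tau$. So there is a constant $C>0$, independent of $\gamma\in W$ and of small $t$, such that almost everywhere
$$|c_t'|\leq\rho_t:=T+t\Big(\lambda T\tau+\frac1T(f\circ c)'\tau'\Big)+Ct^2.$$
Choose $t_1<\eta/C$ so small that, for $t\leq t_1$ and all $\gamma\in W$, the above holds and $\rho_t\geq T/2$.

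We reparametrize $c_t$ using the upper bound $\rho_t$ in place of its actual speed. Let $R_t(s)=\int_0^s\rho_t$. Integration by parts gives
$$R_t(s)=(T+Ct^2)s+\frac tT f(c(s))\tau'(s)+t\int_0^s\Big(\lambda T\tau-\frac1T(f\circ c)\tau''\Big).$$
Hence $R_t$ depends continuously on $(\gamma,t)$ in the uniform norm. It is increasing, with slope at least $T(\beta)/4$. Therefore
$$h(\gamma,t)=c_t\circ R_t^{-1}:[0,R_t(1)]\rightarrow X$$
depends continuously on $(\gamma,t)$. It is $1$-Lipschitz because $|c_t'|\leq\rho_t$, and $h(\gamma,0)=\gamma$. For $0<t\leq t_1$ its duration is
$$R_t(1)=T+tJ(\gamma)+Ct^2<T.\qedhere$$
\end{proof}

\noindent\textbf{Remark.} The lemma applies, in particular, to any timed path whose length is less than its duration, since such a path is not a quasigeodesic. This is why we need no separate argument to exclude a loss of length in a uniform limit.

\subsection{The Deformation}
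We now combine the local deformations.

\begin{theorem}\label{deform}
Suppose that $0<a\leq b$ and that $[a,b]$ is disjoint from $\mathcal{S}(p,q)$. Then there is a homotopy $D_t:\Pa(p,q)\rightarrow\Pa(p,q)$, $0\leq t\leq1$, with $D_0=\mathrm{id}$, such that $T(D_t\gamma)\leq T(\gamma)$ for all $\gamma$ and $t$, and $T(D_1\gamma)<a$ whenever $T(\gamma)\leq b$.
\end{theorem}
\begin{proof}
The set $A=\{a\leq T\leq b\}\subset\Pa(p,q)$ is compact and contains no quasigeodesic. Cover it by finitely many neighborhoods $W_1,\dots,W_m$ from Lemma \ref{local}, with maps $h_i$ rescaled to be defined on $W_i\times[0,1]$. Choose continuous functions $\psi_i:\Pa(p,q)\rightarrow[0,1]$ supported in $W_i$, with $\sum\psi_i>0$ on $A$. Put $g_i(\gamma)=h_i(\gamma,\psi_i(\gamma))$ on $W_i$, and $g_i(\gamma)=\gamma$ elsewhere. Then $g_i$ fixes $\gamma$ if $\psi_i(\gamma)=0$ and strictly decreases its duration otherwise. It is homotopic to the identity through maps that do not increase $T$.

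Let $g=g_m\circ\dots\circ g_1$. Given $\gamma\in A$, take the first $i$ with $\psi_i(\gamma)>0$. The maps before $g_i$ fix $\gamma$, so $T(g\gamma)<T(\gamma)$. By compactness, $T\circ g\leq T-\eta$ on $A$ for some $\eta>0$. Take $D_1=g^N$ with $N\eta>b-a$, and let $D_t$ be the concatenation of the homotopies of its factors.
\end{proof}

\section{Main Estimate}
In this section we show that a long gap in $\mathcal{S}(p,q)$ allows us to shorten all paths from $p$ to $q$, including those whose duration lies above the gap. Fix $a,\epsilon>0$ and set
$$\ell=d+\epsilon,\qquad b=a+(2n+2)\ell+\epsilon.$$
In the next two lemmas we assume that $[a,b]\cap\mathcal{S}(p,q)=\emptyset$, and we let $D_t$ be the homotopy of Theorem \ref{deform}.

Cover $X$ by balls as in Lemma \ref{contract}, with $2r\leq\epsilon$. Since $X$ has covering dimension $n$, this cover has a finite open refinement consisting of $n+1$ families, each made of pairwise disjoint sets \cite{Ostrand}. Let $U_0,\dots,U_n$ be the unions of these families. On each member of the $i$-th family, follow the paths of Lemma \ref{contract} by one fixed shortest path from the center of the ball to $q$. This gives a continuous family of timed paths $\sigma^i(y)$, $y\in U_i$, running from $y$ to $q$, with
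$$T(\sigma^i(y))\leq\ell.$$

Choose continuous functions $\chi_i:X\rightarrow[0,1]$, supported in $U_i$, such that the interiors of the sets $F_i=\{\chi_i=1\}$ cover $X$. By the Lebesgue number lemma, there is $\delta\in(0,\epsilon]$ such that any two points at distance at most $\delta$ lie in a common $F_i$. Finally, put
$$b_i=a+(2(n-i)+1)\ell,\qquad\text{so that } b_0>b_1>\dots>b_n.$$

\begin{definition}
A path $\gamma\in\Pa(p)$ is \textbf{short} if $T(\gamma)\leq b_i$ for every $i$ with $e(\gamma)\in F_i$. It is \textbf{almost short} if $T(\gamma)\leq b_i+\epsilon$ for some $i$ with $e(\gamma)\in F_i$.
\end{definition}

By the choice of $\delta$, a short path followed by a timed path of duration at most $\delta$ is almost short.

\begin{lemma}\label{shorten}
There is a continuous map $S:\Pa(p)\rightarrow\Pa(p)$ that sends almost short paths to short paths and is homotopic to the identity through maps preserving $e$.
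\end{lemma}
\begin{proof}
Suppose that $y=e(\gamma)\in U_j$, and write $\sigma=\sigma^j(y)$. Define
$$H_j(\gamma,t)=\begin{cases}\gamma*\sigma_{2t}*\overline{\sigma_{2t}},&0\leq t\leq\frac12,\\[2pt]
D_{2t-1}(\gamma*\sigma)*\bar\sigma,&\frac12\leq t\leq1.\end{cases}$$
Put $G_j(\gamma)=H_j(\gamma,\chi_j(y))$, and put $G_j(\gamma)=\gamma$ if $y\notin U_j$. The map $G_j$ is continuous and homotopic to the identity through maps preserving $e$. By Theorem \ref{deform}, it has two properties.
\begin{enumerate}
\item[(i)] For every $\gamma$, we have $T(G_j\gamma)\leq T(\gamma)+2\ell$.
\item[(ii)] If $e(\gamma)\in F_j$ and $T(\gamma)\leq b-\ell$, then $T(G_j\gamma)<a+\ell$.
\end{enumerate}

We take $S=G_n\circ\dots\circ G_0$. Let $\gamma$ be almost short, say $y=e(\gamma)\in F_i$ and $T(\gamma)\leq b_i+\epsilon$. By (i), after $G_0,\dots,G_{i-1}$ have been applied, the duration is at most
$$b_i+\epsilon+2i\ell=a+(2n+1)\ell+\epsilon=b-\ell.$$
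By (ii), it is less than $a+\ell$ after $G_i$. By (i), it stays below $a+(2n+1)\ell<b-\ell$ at all later stages.

Let $m\geq i$ be the largest index with $y\in F_m$. Then (ii) applies to $G_m$ as well, and so
$$T(S\gamma)\leq a+\ell+2(n-m)\ell=b_m.$$
Since $b_m\leq b_j$ for every $j$ with $y\in F_j$, the path $S\gamma$ is short.
\end{proof}

\begin{lemma}\label{all}
For every $B$, the inclusion of $\{T\leq B\}$ in $\Pa(p,q)$ is homotopic to a map with values in $\{T\leq b_0\}$.
\end{lemma}
\begin{proof}
Choose a positive integer $N\geq B/\delta$. Cut each $\gamma$ with $T(\gamma)\leq B$ into $N$ pieces of equal duration, $\gamma=\gamma^1*\dots*\gamma^N$. Let $w_0$ be the path of duration zero at $p$, which is short, and define
$$w_k=S(w_{k-1}*\gamma^k).$$
Since $S$ preserves endpoints, the concatenations make sense. By induction, $w_{k-1}*\gamma^k$ is almost short and $w_k$ is short. The maps
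$$\gamma\mapsto w_k*\gamma^{k+1}*\dots*\gamma^N,\qquad 0\leq k\leq N,$$
are continuous, and consecutive ones are homotopic in $\Pa(p,q)$ by Lemma \ref{shorten}. The first is the inclusion. The last takes values in the short paths, which have duration at most $b_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ is not contractible and that $\mathcal{S}(p,q)$ misses $(a_0,\,a_0+(2n+2)d\,]$ for some $a_0\geq0$. By Lemma \ref{critical}, it also misses a neighborhood of the right endpoint. So for $\epsilon$ small and $a=a_0+\epsilon$, it misses the interval $[a,b]$ considered above. The duration is bounded on any singular cycle in $\Pa(p,q)$. By Lemma \ref{all}, every homology class therefore comes from $\{T\leq b_0\}$. This contradicts Lemma \ref{serre} and proves (1).

For (2) we may assume that $X$ has boundary. Its double has dimension $n$, diameter at most $2d$ and no boundary. Apply (1) to lifts of $p$ and $q$. A $\lambda$-concave function on an open subset of $X$ pulls back, by definition, to a $\lambda$-concave function on an open subset of the double. Hence a quasigeodesic in the double projects to a quasigeodesic in $X$ with the same duration, and so with the same length.
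\end{proof}

\section{Serre's Theorem and Extremal Subsets}
All the deformations above were built from gradient flows, reparametrizations and concatenations. As a result, the theorem has a version for the singular strata of $X$.

\begin{definition}
A closed subset $E\subset X$ is \textbf{extremal} if every gradient curve of a $\lambda$-concave function that starts in $E$ remains in $E$.
\end{definition}

See \cite[Section 4]{Pet} for equivalent definitions. The boundary of $X$ is an example. The generalized Lieberman lemma \cite[2.3.2]{Pet} states that a shortest path in the intrinsic metric of $E$ is a quasigeodesic of $X$. This gives one quasigeodesic in $E$ between any two distinct points of a component. The following theorem gives infinitely many.

\begin{theorem}
Let $E\subset X$ be a nonempty connected extremal subset that is not contractible. Let $m$ be its covering dimension and $d_E$ its intrinsic diameter. For all $p,q\in E$ and $a\geq0$, there is a quasigeodesic of $X$ from $p$ to $q$ that lies in $E$ and has length in $(a,\,a+(2m+2)d_E\,]$.
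\end{theorem}
\begin{proof}
We repeat the argument with timed paths in $E$. If $x,y\in E$, the path $\sigma(y)$ of Lemma \ref{contract} is a gradient curve, so it lies in $E$. Hence $E$ is locally contractible and is a retract of a finite polyhedron. Since $E$ is compact and connected, the same paths show that $d_E<\infty$. By the Arzel\`a--Ascoli theorem, any two points of $E$ are joined in $E$ by a timed path of duration at most $d_E$. Lemmas \ref{weak} and \ref{serre} now hold for $E$, with the same proofs.

The timed paths in $E$ form a closed set, so the lengths of the quasigeodesics from $p$ to $q$ that lie in $E$ form a closed subset of $(0,\infty)$. The deformation of Lemma \ref{local} moves each point along a gradient curve and then reparametrizes. It therefore takes paths in $E$ to paths in $E$. Thus Theorem \ref{deform} holds for paths in $E$ whenever $[a,b]$ contains none of these lengths. The argument of Section 5 then applies with $(E,m,d_E)$ in place of $(X,n,d)$.
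\end{proof}

\end{document}
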